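\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[lmargin=3cm, rmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{A matrix diffusion for the $\text{Airy}_1$ process and its transition to Dyson Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a linear diffusion on complex symmetric $n\times n$ matrices which depends on a curvature parameter $r$. For every $r$ its stationary spectrum is the Laguerre orthogonal ensemble, and the largest eigenvalue has the law of a point-to-line last passage time. The dynamics of this eigenvalue has a phase transition. It converges to the $\text{Airy}_1$ process if $rn^{1/3}\to\infty$, and it follows the $\beta=1$ Dyson dynamics if $r=n^{-\gamma}$ with $1/3<\gamma<1$.
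\end{abstract}

\paragraph{2020 Mathematics Subject Classification.} 60B20, 60K35, 60J60

\section{Introduction}

Growth models in the Kardar-Parisi-Zhang (KPZ) class share their limit laws with random matrices, to an extent which depends on the initial data. The $\text{Airy}_2$ process describes both growth from a narrow wedge \cite{PS} and the largest eigenvalue of Hermitian Brownian motion. For flat initial data the statistics at one position are those of the orthogonal ensembles \cite{BR,Fer04}. This led to the conjecture \cite{Sas,BFPS} that the flat limit, the $\text{Airy}_1$ process, describes the largest eigenvalue in the $\beta=1$ Dyson dynamics. Bornemann, Ferrari and Pr\"ahofer \cite{BFP} found numerically that it does not. Since then the link between flat growth and random matrices has been viewed as one which stops at a single position \cite{Fer10}.

FitzGerald and Warren \cite{FW} and FitzGerald \cite{F} found another source of the flat statistics. They showed that reflected Brownian motions with a wall, and PushASEP with a wall, have invariant measures given by point-to-line last passage percolation. They proposed the stationary top particle as a finite version of the $\text{Airy}_1$ process, and \cite{F} raised the question of an algebraic reason for the identities.

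In this paper we lift the Brownian system with a wall to a matrix diffusion, using the complex symplectic group. Its spectrum at each time is exactly an orthogonal ensemble, and its largest eigenvalue converges to the $\text{Airy}_1$ process. We know of no earlier matrix diffusion with these two properties. The model has a parameter which leaves the stationary spectrum unchanged, and the two processes in the conjecture of \cite{Sas,BFPS} appear as its two phases.

A complex Brownian motion $Z$ of variance $v$ has independent, identically distributed real and imaginary parts and $\E|Z(t)|^2=v|t|$. Let $(T(t))_{t\in\R}$ be a lower triangular $n\times n$ matrix of complex Brownian motions, with variance $1$ below the diagonal and $1/2$ on it. Let $W=W^\top$ be a symmetric matrix of complex Brownian motions, with variance $1$ off the diagonal and $2$ on it. All entries are independent apart from this symmetry. For $\alpha\in\R^n$ put $T_\alpha(t)=T(t)-\frac t2\diag(\alpha)$. For $r>0$ we consider the diffusion on complex symmetric matrices
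\begin{equation}\label{sde}
dA=r\left(dT_\alpha\,A+A\,dT_\alpha^\top+dW\right),
\end{equation}
and we let $\lambda_1(t)\ge\ldots\ge\lambda_n(t)$ be the eigenvalues of
\begin{equation*}
\frac1{2r}\log\left(I+A(t)A(t)^*\right).
\end{equation*}
The equation comes from a Brownian motion on $Sp(2n,\mathbb C)/USp(2n)$, and $r^2$ is the scale of the curvature of this space. As $r\to\infty$, $\lambda_1$ becomes the top particle of the system with a wall in \cite{FW}, see Proposition \ref{wall}.

For a positive definite matrix $P$, let $d_k(P)$ be the ratio of its $k$-th and $(k-1)$-th leading principal minors. Write $V(x)=\prod_{i<j}(x_i-x_j)$. Let $G(1,1)$ be the last passage time from $(1,1)$ to the line $i+j=n+1$ for independent exponential weights of rates $\alpha_i+\alpha_{n+1-j}$.

\begin{theorem}\label{invariant}
Let $r>0$ and $\alpha_1,\ldots,\alpha_n>0$. The diffusion \eqref{sde} has a unique invariant probability measure, with density proportional to
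\begin{equation*}
\pi(A)=\prod_{k=1}^n d_k(I+AA^*)^{-\alpha_k/r-(n+1-k)}.
\end{equation*}
Under this measure the law of $(\lambda_1,\ldots,\lambda_n)$ does not depend on $r$. Its density on $\lambda_1>\ldots>\lambda_n>0$ is proportional to $\det(e^{-2\alpha_i\lambda_j})/V(\alpha)$, and $\lambda_1\stackrel d=G(1,1)$.
\end{theorem}

Equal parameters are understood as a limit. When every $\alpha_i=1$ the density is proportional to $V(\lambda)e^{-2\sum\lambda_i}$, which is the Laguerre orthogonal ensemble. The classical dynamics for this ensemble is the following. Let $X$ be a real $n\times(n+1)$ matrix of independent stationary Ornstein-Uhlenbeck processes, $dX_{ij}=n^{-1/2}dB_{ij}-X_{ij}\,dt/(2n)$. The eigenvalues $\mu_1(t)\ge\ldots\ge\mu_n(t)$ of $\frac14XX^\top$ form the Laguerre version of $\beta=1$ Dyson Brownian motion. Thus $\lambda(t)$ and $\mu(t)$ have the same law at each fixed time. Our main result describes the process $\lambda$.

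\begin{theorem}\label{main}
Let $\alpha_1=\ldots=\alpha_n=1$, run \eqref{sde} in stationarity and let $n\to\infty$ with $r=r_n$.
\begin{enumerate}[(i)]
\item Suppose that $rn^{1/3}\to\infty$, and let $\mathcal A_1$ be the $\text{Airy}_1$ process. Then, in the sense of finite-dimensional distributions,
\begin{equation*}
\frac{\lambda_1(2n^{2/3}y)-n}{n^{1/3}}\longrightarrow 2^{1/3}\mathcal A_1(2^{-2/3}y).
\end{equation*}
\item Suppose that $n^{-1+\epsilon}\le r\le n^{-1/3-\epsilon}$ for some $\epsilon>0$. There are $c>0$ and a coupling of $\lambda$ and $\mu$ such that for every fixed $M$, with probability tending to one,
\begin{equation*}
|\lambda_i(t)-\mu_i(t)|\le n^{1/3-c}\qquad\text{for all } i\le n^c \text{ and } 0\le t\le Mn^{2/3}.
\end{equation*}
\end{enumerate}
\end{theorem}

Part (i) includes every fixed $r>0$. For the edge limits of processes such as $\mu$ we refer to \cite{HZ}. The two behaviours are different. Since $X$ is a reversible Markov process, the covariance of $\mu_1$ is a log-convex function of the time lag, and this passes to any limit by the tail bounds of \cite{LR}. The covariance of $\mathcal A_1$ is positive and decays superexponentially \cite{BBF}, so it is not log-convex. The exponent $1/3$ is therefore sharp. We do not treat the critical case where $rn^{1/3}$ is of order one, or the lower eigenvalues in part (i).

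Theorem \ref{invariant} is proved in Section \ref{sec_inv} by computing the time reversal of \eqref{sde}. Part (i) of Theorem \ref{main} is proved in Section \ref{sec_airy}. The logarithms of the singular values of the flow generated by $T$ form a $\beta=2$ Dyson Brownian motion, and we show that the singular vectors solve a last passage problem across these curves. This bounds $\lambda_1$ from below by an $\text{Airy}_1$ process. Theorem \ref{invariant} shows that the two sides have the same marginals in the limit, which forces equality. Part (ii) is proved in Section \ref{sec_dyson}. The eigenvalues satisfy a Dyson equation with a memory term, and the time reversal turns this term into an explicit martingale.

We finish by describing the earlier work on which the proofs build. Bougerol and Jeulin \cite{BJ} related Brownian motion on triangular matrices to Dyson Brownian motion and to point-to-point last passage percolation, see also \cite{ABJ}. Curvature is used as an interpolation parameter by Chapon and Chhaibi \cite{CC}. The closest relatives of Theorem \ref{invariant} are the matrix Dufresne and Bougerol identities of \cite{RV,Ass}, where the noise is rotation invariant. Recovering the Airy sheet from last passage across a line ensemble is the strategy of \cite{DOV,DV}, adapted to positive temperature in \cite{Wu,ACH}. In those papers the weights are positive or the dynamics is monotone. Our weights are complex, and we control cancellations by a conditional form of the eigenvector moment flow of \cite{BY}. Section \ref{sec_dyson} uses the coupling of \cite{BEYY} and the characteristics of \cite{HL}.

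\section{Brownian motion on positive definite matrices}

\subsection{Spherical functions}

For $\zeta\in\R^n$ let $\Delta_\zeta(P)=\prod_kd_k(P)^{\zeta_k}$. If $b$ is lower triangular then
\begin{equation}\label{power}
\Delta_\zeta(bPb^*)=\Delta_\zeta(P)\prod_k|b_{kk}|^{2\zeta_k}.
\end{equation}
Put $\rho_k=\frac{n+1}2-k$ and $R=\diag(\rho)$, and let $dU$ be Haar probability measure on the unitary group. If $P$ has eigenvalues $p_j=e^{r\nu_j}$, the Gelfand-Naimark formula states that
\begin{equation}\label{GN}
\int\Delta_{\xi-\rho}(U^*PU)\,dU=V(\rho)(\det P)^{(n-1)/2}\,\frac{\det(p_i^{\xi_j})}{V(p)V(\xi)}.
\end{equation}
The case $\xi=0$ is Harish-Chandra's function
\begin{equation*}
\Xi(P)=\int\Delta_{-\rho}(U^*PU)\,dU=\prod_{j<k}\frac{r(\nu_j-\nu_k)/2}{\sinh(r(\nu_j-\nu_k)/2)},
\end{equation*}
which satisfies the symmetry formula
\begin{equation}\label{symmetry}
\int\Delta_{-\rho}(U^*PU)\Delta_{-\rho}(U^*P_0U)\,dU=\Xi(P_0^{-1/2}PP_0^{-1/2}).
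\end{equation}
These facts can be found in Chapter IV of \cite{Hel}. Differentiating \eqref{symmetry} in $P_0$ at the identity gives
\begin{equation}\label{meanR}
\frac1{\Xi(P)}\int URU^*\,\Delta_{-\rho}(U^*PU)\,dU=\sum_{j,k}\chi(r(\nu_j-\nu_k))\,v_jv_j^*,\qquad \chi(u)=\frac1u-\frac12\coth\frac u2,
\end{equation}
where $v_j$ are the unit eigenvectors of $P$ and $\chi(0)=0$.

\subsection{Eigenvalues and eigenvectors}

A Hermitian Brownian motion is normalised to have all entries of variance one, so $H=T+T^*$ is an example. Consider the equation
\begin{equation}\label{posBM}
dP=rZ\,dH\,Z^*+r^2(\tfrac n2+c)P\,dt,
\end{equation}
where $c\in\R$ and $Z$ is adapted with $ZZ^*=P$. As $H$ is unitarily invariant, the law of $P$ does not depend on the choice of $Z$, and $UPU^*$ solves the same equation for any fixed unitary $U$. We write the eigenvalues as $e^{r\nu_1}\ge\ldots\ge e^{r\nu_n}$. The next two lemmas are essentially known \cite{NRW,ABJ,BJ}.

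\begin{lemma}\label{pos}
Let $P$ solve \eqref{posBM}.
\begin{enumerate}[(i)]
\item The processes $r^{-1}\log d_k(P)$ are independent standard Brownian motions with drifts $r(\rho_k+c)$.
\item For each $a\in\R$ there is an $\omega$ such that $e^{-\omega t}\Xi(P)(\det P)^a$ is a martingale. After changing measure by this martingale, $\nu$ is a Dyson Brownian motion,
\begin{equation*}
d\nu_j=d\beta_j+\sum_{k\ne j}\frac{dt}{\nu_j-\nu_k}+r(a+c)\,dt.
\end{equation*}
\item Under either measure the eigenvectors can be chosen, after any time $t_0>0$, so that
\begin{equation*}
dv_j^*=\sum_{k\ne j}\Big(\kappa_{jk}\,dH'_{jk}\,v_k^*-\tfrac12\kappa_{jk}^2v_j^*\,dt\Big),\qquad\kappa_{jk}=\frac r{2\sinh(r(\nu_j-\nu_k)/2)}.
\end{equation*}
Here $H'$ is a Hermitian Brownian motion whose off-diagonal increments after $t_0$ are independent of the pair $(\nu,P|_{[0,t_0]})$.
\end{enumerate}
\end{lemma}

\begin{proof}
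Take $Z$ to be lower triangular. By It\^o's formula the logarithm of the $k$-th leading minor has differential $r\sum_{i\le k}dH_{ii}+r^2(k(\frac n2+c)-\frac{k^2}2)dt$, which gives (i).

Now take $Z=P^{1/2}$ and let $dH'$ be $dH$ written in the eigenbasis of $P$. Second order perturbation theory gives the equation in (iii), together with
\begin{equation*}
d\nu_j=dH'_{jj}+\sum_{k\ne j}\frac r2\coth\frac{r(\nu_j-\nu_k)}2\,dt+rc\,dt.
\end{equation*}
The eigenvalues do not collide at positive times and are driven by the diagonal of $H'$ alone. This proves (iii) for the original measure. By (i), $e^{-\omega t}(\det P)^a\Delta_{-\rho}(U^*PU)$ is a martingale for every $U$, with the same $\omega$, and we average over $U$. The resulting density depends only on $\nu$, so it preserves (iii). It adds $ra+\partial_{\nu_j}\log\Xi$ to the drift of $\nu_j$, which gives (ii).
\end{proof}

Define the lower triangular flow $b(s,t)$, $t\ge s$, by $d_tb=r\,dT_\alpha\,b$ and $b(s,s)=I$. Its diagonal satisfies
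\begin{equation*}
|b_{kk}(s,t)|^2=e^{r(B_k(t)-B_k(s))},\qquad B_k(t)=H_{kk}(t)-\alpha_kt.
\end{equation*}
The bracket of any two entries of $T$ and $W$ is zero unless one of them is conjugated. The It\^o and Stratonovich forms of this equation therefore agree, and the same is true of \eqref{sde}.

\begin{lemma}\label{triangular}
Let $\alpha=0$ and $P(t)=b(0,t)^*b(0,t)$.
\begin{enumerate}[(i)]
\item After conjugation by an independent Haar unitary matrix, $P$ has the law in Lemma \ref{pos} (ii) with $a=c=0$ and $P(0)=I$.
\item Let $\Pi$ be the order reversing permutation matrix. For fixed $t$, the process $(\Pi\, b(t-u,t)^\top\Pi)_{u\ge0}$ has the law of $(b(0,u))_{u\ge0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $dT^*dT=(\frac n2I+R)dt$. Hence for $\alpha=r\rho$ the process $P$ solves \eqref{posBM} with $Z=b^*$ and $c=0$. By Girsanov's theorem and \eqref{power}, the density on $[0,t]$ of the law for $\alpha=0$ with respect to the law for $\alpha=r\rho$ is a constant multiple of $\prod_k|b_{kk}|^{2\rho_k}=\Delta_{-\rho}(P(t)^{-1})$. Its average over conjugations is $\Xi(P(t)^{-1})=\Xi(P(t))$, which proves (i). The process in (ii) solves the equation for $b$ with the noise $\Pi(T(t)-T(t-u))^\top\Pi$, which has the law of $T$.
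\end{proof}

We also need the inequality of Carbery and Wright \cite{CW}. If $f\ne0$ is a polynomial of degree at most $d$ in Gaussian variables, or an $L^2$ limit of such polynomials, then
\begin{equation}\label{CW}
\PP(|f|\le\varepsilon\,\E|f|)\le Cd\,\varepsilon^{1/d}
\end{equation}
with an absolute constant $C$.

\section{The invariant measure}\label{sec_inv}

\subsection{The stationary solution and the wall}

The solution of \eqref{sde} is
\begin{equation}\label{solution}
A(t)=b(s,t)A(s)b(s,t)^\top+r\int_s^tb(u,t)\,dW(u)\,b(u,t)^\top,
\end{equation}
where the integral is a Wiener integral given $T$. The stationary system of reflected Brownian motions with a wall from \cite{FW} is
\begin{equation*}
Y_k(t)=\sup_{s\le t}Y_k(s,t),\qquad Y_k(s,t)=\sup_{s=t_0\le\ldots\le t_k=t}\sum_{i=1}^k\big(B_i(t_i)-B_i(t_{i-1})\big).
\end{equation*}

\begin{proposition}\label{wall}
Let $\alpha_1,\ldots,\alpha_n>0$. Then $A(t)=r\int_{-\infty}^tb(u,t)\,dW(u)\,b(u,t)^\top$ is a stationary solution of \eqref{sde}, and its marginal is the only invariant probability measure. If $A_k$ is the top left $k\times k$ block of $A$, then as $r\to\infty$,
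\begin{equation*}
\frac1{2r}\log\left(1+\|A_k(t)\|^2\right)\longrightarrow Y_k(t)\quad\text{in probability}.
\end{equation*}
\end{proposition}

\begin{proof}
Condition on the diagonal of $T$. The entry $b_{ji}(s,t)$ is then an orthogonal sum of iterated Wiener integrals, one for each chain $i=i_1<\ldots<i_m=j$. The term for a given chain has second moment
\begin{equation*}
r^{2(m-1)}\int_{s=t_0<\ldots<t_m=t}\exp\Big(r\sum_{l=1}^m\big(B_{i_l}(t_l)-B_{i_l}(t_{l-1})\big)\Big)dt_1\ldots dt_{m-1}.
\end{equation*}
For $j\le k$ the second moment of $b_{ji}(s,t)$ is thus at most $C_n(1+r^2(t-s))^ne^{rY_k(s,t)}$. Its fourth moment is at most a constant times the square of this, as the chaos has bounded degree. Since $Y_k(s,t)/(t-s)\to-\min_{i\le k}\alpha_i$ as $s\to-\infty$, the integral defining $A(t)$ converges and $b(s,t)\to0$ in probability. Letting $s\to-\infty$ in \eqref{solution} gives uniqueness.

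The same bounds show that the conditional mean of $\|A_k(t)\|^2$ is at most $e^{2rY_k(t)+o(r)}$. The chain $1<2<\ldots<k$ and Laplace's method show that the conditional mean of $|A_{kk}(t)|^2$ is at least $e^{2rY_k(t)-o(r)}$. The limit follows from Markov's inequality and \eqref{CW}.
\end{proof}

With Theorem \ref{invariant}, this recovers the identity $Y_n(t)\stackrel d=G(1,1)$ of \cite{FW} as the infinite curvature limit of an identity for a whole spectrum.

\subsection{A symplectic Brownian motion}

We now start \eqref{sde} from a given matrix $A(0)$ and write $b=b(0,t)$. Let $\mathbb Q$ be the law of the noise $(T_\alpha,W)$ for the particular drifts $\alpha_k=-rk$. Define
\begin{equation*}
N(t)=b^{-1}\big(I+A(t)A(t)^*\big)(b^*)^{-1}.
\end{equation*}

\begin{lemma}\label{symplectic}
Under $\mathbb Q$ the process $N$ solves \eqref{posBM} with $c=\frac{n+1}2$, for some Hermitian Brownian motion. If $U$ is unitary, replacing $A(0)$ by $UA(0)U^\top$ changes the law of the process $(N,\lambda)$ into that of $(UNU^*,\lambda)$.
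\end{lemma}

\begin{proof}
Define $2n\times2n$ matrices by
\begin{equation*}
\mathbf T=\begin{pmatrix}-T_\alpha&W\\0&T_\alpha^\top\end{pmatrix},\qquad
\mathbf H=\begin{pmatrix}-H&W\\W^*&H^\top\end{pmatrix},\qquad
J=\begin{pmatrix}0&I\\-I&0\end{pmatrix},
\end{equation*}
and let $dg=rg\,d\mathbf T$ with $g(0)=I$. Then $gJg^\top=J$, and the lower right block of $g$ is $b^\top$. Put $F=(I,A(0))$. Comparing differentials shows that $Fg=b^{-1}(I,A(t))$. Hence $N=F\mathbf PF^*$, where $\mathbf P=gg^*$.

The martingale part of $\mathbf T+\mathbf T^*$ is $\mathbf H$, and its drift is diagonal with entries $\alpha_k$ in the upper block and $-\alpha_k$ in the lower block. The bracket $d\mathbf T\,d\mathbf T^*/dt$ is diagonal with entries $n+k+\frac12$ and $n-k+\frac12$ in the two blocks. For $\alpha_k=-rk$ the dependence on $k$ cancels, and
\begin{equation}\label{bigP}
d\mathbf P=rg\,d\mathbf H\,g^*+r^2(n+\tfrac12)\mathbf P\,dt.
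\end{equation}

The matrix $\mathbf H(t)$ has density proportional to $\exp(-\tr\mathbf H^2/4t)$ on the Hermitian elements of the symplectic Lie algebra. So $\mathbf H$ is invariant under conjugation by the group $USp(2n)$ of unitary symplectic matrices. The matrix $O=N^{-1/2}Fg$ has orthonormal rows, and $OJO^\top=0$ because $A(0)$ is symmetric. It is therefore the upper half of an element of $USp(2n)$, and $\int O\,d\mathbf H\,O^*$ is a Hermitian Brownian motion. Multiplying \eqref{bigP} by $F$ and $F^*$ proves the first statement.

By the polar decomposition in the symplectic group we may replace $g$ by $\mathbf P^{1/2}$ in \eqref{bigP}. Hence the law of $\mathbf P$ is invariant under conjugation by $USp(2n)$. Replacing $A(0)$ by $UA(0)U^\top$ replaces $F$ by $UF\mathbf U$, where $\mathbf U=\diag(U^*,U^\top)\in USp(2n)$. The lower right block of $\mathbf P$ is $(b^*b)^\top$, and that of $\mathbf U\mathbf P\mathbf U^*$ is $(U^*b^*bU)^\top$. The numbers $e^{2r\lambda_i}$ are the eigenvalues of $Nb^*b$, so the second statement follows.
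\end{proof}

\subsection{Time reversal}

Put $\zeta_k=-\alpha_k/r-(n+1-k)$, so that $\pi(A)=\Delta_\zeta(I+AA^*)$, and put $\omega=\frac12\sum_k(\alpha_k^2-r^2k^2)$. We write $\E^\alpha_A$ and $\E^{\mathbb Q}_A$ for expectations with $A(0)=A$.

\begin{proposition}\label{reversal}
Under $\mathbb Q$ the process $e^{-\omega t}\Delta_\zeta(N(t))$ is a martingale started from $\pi(A(0))$. For any non-negative functional $\Phi$ of paths on $[0,t]$,
\begin{equation*}
\int\pi(A)\,\E^\alpha_A\big[\Phi(A(t-\cdot))\big]\,dA=\int\E^{\mathbb Q}_A\big[\Phi(A(\cdot))\,e^{-\omega t}\Delta_\zeta(N(t))\big]\,dA.
\end{equation*}
\end{proposition}

\begin{proof}
By Lemma \ref{symplectic} and Lemma \ref{pos} (i), the processes $r^{-1}\log d_k(N)$ are independent Brownian motions with drifts $r(n+1-k)$. The first claim follows from
\begin{equation*}
r^2\sum_k\Big(\tfrac12\zeta_k^2+(n+1-k)\zeta_k\Big)=\tfrac12\sum_k\big(\alpha_k^2-r^2(n+1-k)^2\big)=\omega.
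\end{equation*}

For fixed noise, the map $A(0)\mapsto A(t)$ in \eqref{solution} is affine with real Jacobian $|\det b|^{2(n+1)}$. The reversed path solves \eqref{sde} with the noise $T_\alpha(t-\cdot)-T_\alpha(t)$ and $W(t-\cdot)-W(t)$. This noise has parameter $-\alpha$, and its flow at time $t$ is $b^{-1}$. Changing variables from $A(0)$ to $A(t)$ turns the left hand side into
\begin{equation*}
\int\E^{-\alpha}_A\Big[\Phi(A(\cdot))\,\pi(A(t))\,|\det b|^{2(n+1)}\Big]dA.
\end{equation*}
The density of the law with parameter $-\alpha$ with respect to $\mathbb Q$ is $e^{-\omega t}\prod_k|b_{kk}|^{2(\alpha_k/r-k)}$. The total power of $|b_{kk}|^2$ is then $-\zeta_k$, and \eqref{power} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
Taking $\Phi$ to be a function of the initial point shows that $\pi(A)dA$ is invariant. Write $A=U\diag(\sigma)U^\top$ with $U$ unitary, so that $I+AA^*=U\diag(p)U^*$ with $p_i=1+\sigma_i^2=e^{2r\lambda_i}$. In these co-ordinates Lebesgue measure is a multiple of $V(p)\,dp\,dU$, see \cite{Hua}. We apply \eqref{GN} with $\xi_k=\zeta_k+\rho_k=-\alpha_k/r-\frac{n+1}2$. The factors $V(p)$ cancel, and the image of $\pi(A)dA$ is proportional to
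\begin{equation*}
\frac{\det(p_j^{-\alpha_i/r-1})}{V(\alpha)}\,dp=(2r)^n\,\frac{\det(e^{-2\alpha_i\lambda_j})}{V(\alpha)}\,d\lambda.
\end{equation*}
This has finite mass, and uniqueness was shown in Proposition \ref{wall}. The largest co-ordinate under this density has the law of $G(1,1)$ by the symmetrised RSK correspondence \cite{BR}, see Section 2 of \cite{FW}.
\end{proof}

\section{Convergence to the $\text{Airy}_1$ process}\label{sec_airy}

Throughout this section $\theta=rn^{1/3}\to\infty$, and $b$ denotes the flow with $\alpha=0$. The flow with all $\alpha_i=1$ is $e^{-r(t-s)/2}b(s,t)$. We write $o_P(1)$ for a term tending to zero in probability.

\subsection{The Airy sheet}

Let $P(t)=b(0,t)^*b(0,t)$ have eigenvalues $e^{r\nu_j(t)}$. Put $s_x=2n^{2/3}x$ and $t_y=n+2n^{2/3}y$, and define
\begin{equation*}
L_j(y)=\frac{\nu_j(t_y)-n-t_y}{n^{1/3}},\qquad S_n(x,y)=\frac{r^{-1}\log\|b(s_x,t_y)\|^2-n-(t_y-s_x)}{n^{1/3}}.
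\end{equation*}
For $u\le y$, the last passage value across the curves $L$ from $(u,j)$ to $(y,1)$ is
\begin{equation}\label{lpp}
L[(u,j)\to y]=L_1(y)-L_j(u)-\min_{u\le u_{j-1}\le\ldots\le u_1\le y}\sum_{i<j}(L_i-L_{i+1})(u_i).
\end{equation}
It is non-decreasing in $j$. We use the following known facts.

\begin{enumerate}[(a)]
\item By Lemma \ref{triangular}, $\nu$ is a Dyson Brownian motion started from zero. Hence $L$ converges in law, locally uniformly, to the parabolic Airy line ensemble $\mathcal L_1>\mathcal L_2>\ldots$, see \cite{CH}. The $\text{Airy}_2$ process $\mathcal L_1(y)+y^2$ is stationary and ergodic \cite{PS}.
\item The Airy sheet $\mathcal S$ is a continuous random function on $\R^2$ whose law is invariant under diagonal shifts. It can be coupled with $\mathcal L$ so that $\mathcal S(0,\cdot)=\mathcal L_1$ and, almost surely, for all rational $x>0$, $y$, $y'$ and all sufficiently large $K$,
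\begin{equation*}
\mathcal S(x,y')-\mathcal S(x,y)=\mathcal L[(-\sqrt{K/2x},K)\to y']-\mathcal L[(-\sqrt{K/2x},K)\to y].
\end{equation*}
This is Definition 1.2 and Theorem 1.3 of \cite{DOV}.
\item The process $\sup_x\mathcal S(x,y)$ is the KPZ fixed point at time one from flat initial data \cite{NQR}. This has the law of $2^{1/3}\mathcal A_1(2^{-2/3}y)$, and its marginal is $2^{-2/3}$ times a Tracy-Widom GOE variable \cite{MQR}.
\end{enumerate}
By stationarity of the increments of $T$ and Lemma \ref{triangular} (ii), both $S_n(x,x+\cdot)$ and $S_n(y-\cdot,y)$ have the law of $L_1$. In particular $S_n$ is tight as a continuous function of either variable when the other is fixed.

We need one bound on all of the curves. For an $n\times n$ GUE matrix $H(1)$ we have \cite{HT}
\begin{equation*}
\E\tr e^{\sigma H(1)}=e^{\sigma^2/2}\sum_{k\ge0}\binom n{k+1}\frac{\sigma^{2k}}{k!}.
\end{equation*}
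Now $\binom n{k+1}(k+1)!\le n^{k+1}e^{-k^2/2n}\le n^{k+1}e^{\sigma^2/2-k\sigma/\sqrt n}$. The expectation is therefore at most $e^{\sigma^2}\sqrt n\,I_1(2\sigma'\sqrt n)/\sigma'$, where $\sigma'=\sigma e^{-\sigma/(2\sqrt n)}$ and $I_1(z)\le Ce^z/\sqrt z$ is the Bessel function. For $\sigma$ of order $n^{1/6}$ this is $O(e^{2\sigma\sqrt n})$. Taking $\sigma=n^{-1/3}\sqrt{t_y}$ gives
\begin{equation}\label{expmoment}
\E\sum_{k=1}^ne^{L_k(y)}\le C,
\end{equation}
uniformly for large $n$ and $y$ in a compact set.

\begin{proposition}\label{sheet}
If $\theta\to\infty$, the finite-dimensional distributions of $S_n$ converge to those of $\mathcal S$.
\end{proposition}

\subsection{The eigenvector flow}

Fix $x>0$, an integer $K\ge1$ and an interval $[y_0,y_1]$. Since $\|b(s,t)\|=\|P(t)^{1/2}P(s)^{-1/2}\|$, the functions $L$ and $S_n(x,\cdot)$ are unchanged by a unitary conjugation of $P$. By Lemma \ref{triangular} we may therefore take $P$ to be the process in Lemma \ref{pos} (ii). Define the row vectors
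\begin{equation*}
\psi_j(y)=e^{rs_x/2}\,v_j(t_y)^*P(s_x)^{-1/2}.
\end{equation*}
Then $e^{\theta S_n(x,y)/2}$ is the norm of the matrix with rows $e^{\theta L_j/2}\psi_j$, and so
\begin{equation}\label{sandwich}
e^{\theta L_1(y)}|\psi_1(y)|^2\le e^{\theta S_n(x,y)}\le\sum_je^{\theta L_j(y)}|\psi_j(y)|^2.
\end{equation}
We rescale time in Lemma \ref{pos} (iii), and for the rest of this section use $\kappa$ and $H'$ for the rescaled quantities. This gives
\begin{equation}\label{flow}
d\psi_j=\sum_{k\ne j}\kappa_{jk}\,dH'_{jk}\,\psi_k-\tfrac12\gamma_j\psi_j\,dy,\qquad\kappa_{jk}^2=\frac{2\theta^2e^{-\theta|L_j-L_k|}}{(1-e^{-\theta|L_j-L_k|})^2},\qquad\gamma_j=\sum_{k\ne j}\kappa_{jk}^2.
\end{equation}
The noise after $y_0$ is independent of $(L,\psi(y_0))$.

Let $\mathcal E$ be the event that, on $[y_0,y_1]$ and for all $j\le K$,
\begin{equation*}
|L_j|\le C_0,\qquad L_j-L_{j+1}\ge1/C_0,\qquad\int_{y_0}^{y_1}\sum_ke^{L_k(y)}dy\le C_0,
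\end{equation*}
and that $L_1,\ldots,L_K$ obey a given modulus of continuity. By (a) and \eqref{expmoment} we can choose $C_0$ and the modulus so that $\PP(\mathcal E)$ is as close to one as we wish for all large $n$. Constants and $o(\cdot)$ terms below are uniform on $\mathcal E$. For $j\le K$ we have $\kappa_{jk}^2\le C\theta^2e^{-\theta/C_0}e^{L_k}$ on this event. Thus, for some $c>0$ and large $n$,
\begin{equation}\label{eta}
\eta:=\sum_{j\le K}\int_{y_0}^{y_1}\gamma_j\,dy\le e^{-c\theta}.
\end{equation}

The rates between the lower curves can be large, and we avoid estimating them by conditioning. Let $\mathcal H$ be generated by $L$, $\psi(y_0)$ and the noises $H'_{kl}$ with $k\ne l$ and $k,l>K$. Put $m_j(y)=\E[|\psi_j(y)|^2\mid\mathcal H]$. The remaining noises are still Brownian motions given $\mathcal H$, and $\sum_j|\psi_j|^2$ is constant. It\^o's formula therefore gives
\begin{equation}\label{moment}
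m_j'=\sum_{k\ne j}\kappa_{jk}^2m_k-\gamma_jm_j\qquad\text{for } j\le K.
\end{equation}

\begin{lemma}\label{tropical}
Let $f=2\theta^2\sum_{k>K}e^{\theta L_k}m_k$ and
\begin{equation*}
\Sigma_1(y)=\sum_{j\le K}e^{\theta L[(y_0,j)\to y]}e^{\theta L_j(y_0)}m_j(y_0),\qquad\Sigma_2(y)=\int_{y_0}^ye^{\theta L[(u,K)\to y]}f(u)\,du.
\end{equation*}
For fixed $y\in(y_0,y_1]$ we have $e^{\theta L_1(y)}m_1(y)=e^{o(\theta)}(\Sigma_1(y)+\Sigma_2(y))$ on $\mathcal E$.
\end{lemma}

\begin{proof}
We regard \eqref{moment} as a linear system for $m_1,\ldots,m_K$ with the sources
\begin{equation*}
f_j=\sum_{k>K}\kappa_{jk}^2m_k=(1+o(1))e^{-\theta L_j}f.
\end{equation*}
If $p(u,j;y)$ is the $(1,j)$ entry of its fundamental matrix from $u$ to $y$, then
\begin{equation*}
m_1(y)=\sum_{j\le K}\Big(p(y_0,j;y)m_j(y_0)+\int_{y_0}^yp(u,j;y)f_j(u)\,du\Big).
\end{equation*}
The entry $p(u,j;y)$ is a sum over jump paths from $j$ to $1$ in $\{1,\ldots,K\}$, integrated over the jump times. A jump from $k$ to $l$ has weight $\kappa_{kl}^2$, and the killing contributes a factor between $e^{-\eta}$ and $1$.

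Let $\Gamma\le2C_0$ be the minimum in \eqref{lpp}. A path from $j$ to $1$ makes its first crossings of the gaps $j-1,\ldots,1$ in that order. So if it has $d$ jumps, the sum of the quantities $|L_k-L_l|$ over these jumps is at least $\max(\Gamma,d/C_0)$. Hence
\begin{equation*}
p(u,j;y)\le\sum_{d\ge0}(C\theta^2)^de^{-\theta\max(\Gamma,d/C_0)}\le e^{-\theta\Gamma+o(\theta)}.
\end{equation*}
For fixed $\delta>0$ and $y-u\ge\delta$, the matching lower bound follows by keeping only nearest neighbour paths with jump times close to a minimiser. We have shown that
\begin{equation*}
e^{\theta(L_1(y)-L_j(u))}p(u,j;y)\le e^{\theta L[(u,j)\to y]+o(\theta)},
\end{equation*}
with equality if $y-u\ge\delta$ or $j=1$. This identifies the initial terms with $\Sigma_1$, and bounds the source terms above by $e^{o(\theta)}\Sigma_2$. For the lower bound on the source terms we keep $j=K$ when $y-u\ge\delta$, and $j=1$ otherwise. In the second case $L[(u,K)\to y]-L[(u,1)\to y]$ tends to zero with $\delta$, by the modulus of continuity.
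\end{proof}

The next lemma shows that cancellations in \eqref{flow} are invisible on the KPZ scale.

\begin{lemma}\label{nocancel}
For fixed $y\in(y_0,y_1]$ we have $S_n(x,y)=L_1(y)+\theta^{-1}\log m_1(y)+o_P(1)$.
\end{lemma}

\begin{proof}
We may work on $\mathcal E$. We have $\kappa_{1k}^2\ge e^{-\theta(L_1-L_k)}$ once $\theta\ge1$. By \eqref{sandwich}, and then \eqref{moment} with $j=1$,
\begin{equation*}
\E\Big[\int_{y_0}^ye^{\theta(S_n(x,u)-L_1(u))}du\Bigm|\mathcal H\Big]\le\int_{y_0}^y\Big(m_1+\sum_{k>1}\kappa_{1k}^2m_k\Big)du\le Cm_1(y).
\end{equation*}
Markov's inequality and the tightness of $S_n(x,\cdot)-L_1$ as a continuous function give the upper bound on $S_n(x,y)$.

For the lower bound we expand $\psi=\sum_{d\ge0}\psi^{(d)}$ in Wiener chaos with respect to the noises $H'_{jk}$ with $j\wedge k\le K$, conditionally on $\mathcal H$. The terms are the iterated integrals defined by
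\begin{equation*}
d\psi_j^{(d)}=\sum_{k:\,j\wedge k>K}\kappa_{jk}\,dH'_{jk}\,\psi_k^{(d)}-\tfrac12\gamma_j\psi_j^{(d)}dy+\sum_{k:\,j\wedge k\le K}\kappa_{jk}\,dH'_{jk}\,\psi_k^{(d-1)},
\end{equation*}
where $\kappa_{jj}=0$, $\psi^{(-1)}=0$ and only $\psi^{(0)}$ is non-zero at $y_0$. Let $m_j^{(d)}$ be their conditional second moments and $M_d=\sum_jm_j^{(d)}$. The matrix $(\kappa_{jk}dH'_{jk})$ is anti-Hermitian. The first sum therefore contributes no martingale term to $\sum_j|\psi_j^{(d)}|^2$, and its bracket is absorbed by the damping. This gives
\begin{equation*}
M_d'\le\sum_{j\wedge k\le K}\kappa_{jk}^2m_k^{(d-1)}\le M_{d-1}\sum_{j\le K}\gamma_j.
\end{equation*}
For $d=1$ we use the first inequality, with $m_k^{(0)}\le m_k$ for $k>K$ and $m_k^{(0)}\le m_k(y_0)$ for $k\le K$. On $[y_0,y]$ we obtain
\begin{equation*}
M_1\le M_*:=\sum_{j\le K}\Big(m_j(y_0)+\int_{y_0}^yf_j\,du\Big),\qquad\text{and then}\qquad M_d\le\eta^{d-1}M_*.
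\end{equation*}
Lemma \ref{tropical} implies that $m_1(y)\ge e^{-C\theta}M_*$. By \eqref{eta} there is a degree $D$, independent of $n$, such that $\sum_{d>D}M_d(y)=o(m_1(y))$. We apply \eqref{CW} to $|\sum_{d\le D}\psi_1^{(d)}(y)|^2$ and Markov's inequality to the remainder. For each $\varepsilon>0$ this gives
\begin{equation*}
\PP\big(|\psi_1(y)|^2\le\varepsilon\,m_1(y)\mid\mathcal H\big)\le C_D\,\varepsilon^{1/2D}+o(1).
\end{equation*}
The first inequality in \eqref{sandwich} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sheet}]
By invariance under diagonal shifts it is enough to consider finitely many positive values of $x$. Pass to a subsequence along which $L$ and the functions $S_n(x,\cdot)$ converge jointly in law, to $\mathcal L$ and $\tilde S(x,\cdot)$. Enlarge the probability space so that it carries an Airy sheet coupled to $\mathcal L$ as in (b). We show that $\tilde S(x,\cdot)=\mathcal S(x,\cdot)$ for each $x$.

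Fix rational numbers $x'>0$ and $y^-<y<y^+$. Take any $K$ for which $y_0=-\sqrt{K/2x'}$ is less than $y^-$, and put $\ell(\cdot)=L[(y_0,K)\to\cdot]$. Two crossing paths can exchange their final segments. It follows that $L[(y_0,j)\to\cdot]-\ell$ is non-increasing for $j\le K$, and that $L[(u,K)\to\cdot]-\ell$ is non-decreasing on $[u,\infty)$ for $u\ge y_0$. Thus $e^{-\theta\ell}\Sigma_1$ is non-increasing and $e^{-\theta\ell}\Sigma_2$ is non-decreasing. Lemmas \ref{tropical} and \ref{nocancel} now give
\begin{equation*}
S_n(x,y)-\ell(y)\le\max_\pm\big(S_n(x,y^\pm)-\ell(y^\pm)\big)+o_P(1).
\end{equation*}
In the limit this inequality holds almost surely, for all $K$ at once. By (b) and continuity, the function $h=\tilde S(x,\cdot)-\mathcal S(x',\cdot)$ satisfies
\begin{equation}\label{maxprinciple}
h(y)\le\max(h(y^-),h(y^+))\qquad\text{for all } y^-<y<y^+.
\end{equation}

Both $\tilde S(x,y)+(x-y)^2$ and $\mathcal S(x',y)+(x'-y)^2$ are $\text{Airy}_2$ processes in $y$, so the family $h(y)-2(x-x')y$ is tight. If $x'<x$, then almost surely $h(y^-)\to-\infty$ along some sequence $y^-\to-\infty$, and \eqref{maxprinciple} shows that $h$ is non-decreasing. In the same way $h$ is non-increasing if $x'>x$. Letting $x'\to x$ from both sides shows that $\tilde S(x,\cdot)-\mathcal S(x,\cdot)$ is constant. The two $\text{Airy}_2$ processes have the same long run average by ergodicity, so the constant is zero.
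\end{proof}

\subsection{Proof of Theorem \ref{main} part (i)}

\begin{proof}
Put $\hat\lambda_n(y)=n^{-1/3}(\lambda_1(t_y)-n)$. By stationarity it is enough to find the limit of this process. We first show that for fixed $x$ and $y$,
\begin{equation}\label{lower}
\hat\lambda_n(y)\ge S_n(x,y)-o_P(1).
\end{equation}

Let $v(x')$ be a top left singular vector of $b(s_{x'},t_y)$, and write $v=v(x)$. By Lemma \ref{triangular} (ii), the overlap $|\langle v,v(x')\rangle|^2$ for $x'\in[x-1,x]$ has the law of $|\psi_1|^2$ for a solution of \eqref{flow} started from the first co-ordinate vector. By \eqref{moment} with $K=1$ its conditional mean is at least $e^{-\eta}$. So by \eqref{eta},
\begin{equation}\label{frozen}
\int_{x-1}^x\big(1-|\langle v,v(x')\rangle|^2\big)dx'=o_P(1).
\end{equation}

For a fixed vector $z$, the process $z^\top Wz$ is a complex Brownian motion of variance $2|z|^4$. Condition on $T$ and $A(s_{x-1})$. By \eqref{solution}, $v^*A(t_y)\bar v$ is then a constant plus a circular complex Gaussian variable of variance
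\begin{equation*}
\sigma^2=2r^2\int_{s_{x-1}}^{t_y}e^{-2r(t_y-u)}|b(u,t_y)^*v|^4du\ge4\theta^2e^{2rn}\int_{x-1}^xe^{2\theta S_n(x',y)}|\langle v,v(x')\rangle|^4dx'.
\end{equation*}
By \eqref{frozen} and the tightness of $S_n(\cdot,y)$ we have $\log\sigma^2\ge2rn+2\theta(S_n(x,y)-o_P(1))$. The conditional probability that $|v^*A(t_y)\bar v|^2\le\varepsilon\sigma^2$ is at most $\varepsilon$. Since $e^{2r\lambda_1}\ge|v^*A\bar v|^2$, this proves \eqref{lower}.

By Theorem \ref{invariant}, $4\lambda_1$ has the law of the largest eigenvalue of a real $n\times(n+1)$ Wishart matrix. Johnstone's theorem \cite{Joh} states that $(4\lambda_1-4n)/(2^{4/3}n^{1/3})$ converges to the Tracy-Widom GOE law. By (c), $\hat\lambda_n(y)$ therefore converges in law to $\sup_x\mathcal S(x,y)$ for each fixed $y$.

Now fix $y_1,\ldots,y_m$ and take a joint subsequential limit of the variables $\hat\lambda_n(y_i)$ and $S_n(x,y_i)$, with $x$ rational. By Proposition \ref{sheet} and \eqref{lower} the limit satisfies $\hat\lambda(y_i)\ge\sup_x\mathcal S(x,y_i)$. The two sides have the same law, so they are almost surely equal. Their joint law is given by (c).
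\end{proof}

\section{The Dyson regime}\label{sec_dyson}

In this section all $\alpha_i=1$, the process is stationary and $n^{-1+\epsilon}\le r\le n^{-1/3-\epsilon}$, so that $\epsilon\le1/3$. We put $\delta=\epsilon/10$ and $K=\lceil n^\delta\rceil$, and consider times $0\le t\le Mn^{2/3}$. Constants may depend on $\epsilon$ and $M$. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$.

We use the rigidity of the Laguerre orthogonal ensemble. There are numbers $\bar\lambda_j$, with $n-\bar\lambda_j$ comparable to $n^{1/3}j^{2/3}$ for $j\le n/2$, such that outside an event of negligible probability
\begin{equation}\label{rigid}
|\lambda_j-\bar\lambda_j|\le n^{1/3+\delta/20}j^{-1/3}\quad(j\le n/2),\qquad|\lambda_j-\bar\lambda_j|\le n^{1/2+\delta}\quad(j>n/2).
\end{equation}
The first bound is Theorem 2.10 of \cite{BEKYY}. The second follows from Gaussian concentration, since singular values are $1$-Lipschitz functions of a matrix. We call a configuration \emph{regular} if it satisfies \eqref{rigid}.

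\subsection{The eigenvalue equations}

Let $u_i$ be the unit eigenvectors of $I+AA^*$, and define
\begin{equation*}
a_i=1-e^{-2r\lambda_i},\qquad F_i(\lambda)=\frac12\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-1,\qquad\ell_i=r\sum_j\chi(2r(\lambda_i-\lambda_j)).
\end{equation*}
The dependence of the eigenvalues on their past is contained in the memory terms
\begin{equation*}
e_i(t)=\E\big[r\,u_i(t)^*Ru_i(t)\mid\lambda(s),\,0\le s\le t\big]-\ell_i(t).
\end{equation*}

\begin{lemma}\label{eigsde}
There is a standard Brownian motion $\beta$ in $\R^n$, with respect to the filtration generated by $(\lambda(t))_{t\ge0}$, such that
\begin{equation*}
d\lambda_i=\sqrt{a_i}\,d\beta_i+\big(a_i(F_i(\lambda)+e_i)+r(1-a_i)\big)dt.
\end{equation*}
\end{lemma}

\begin{proof}
The matrices with a repeated or zero singular value form a set of real codimension two, which the elliptic diffusion $A$ does not hit. Write $A=U\Sigma U^\top$, where $\Sigma=\diag(\sigma)$ and $U$ has columns $u_i$. If $E=U^*dA\,\bar U$, second order perturbation theory gives
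\begin{equation*}
d\sigma_i=\re E_{ii}+\frac{(\im E_{ii})^2}{2\sigma_i}+\sum_{j\ne i}\Big(\frac{(\re E_{ij})^2}{\sigma_i-\sigma_j}+\frac{(\im E_{ij})^2}{\sigma_i+\sigma_j}\Big).
\end{equation*}
Here $E=r(\tau\Sigma+\Sigma\tau^\top+dW'-\Sigma\,dt)$, where $\tau=U^*dT\,U$ and $W'$ is a copy of $W$. As $\tau+\tau^*$ is the increment of a Hermitian Brownian motion, we have $|\tau_{ij}|^2+|\tau_{ji}|^2=dt$ for all $i,j$ and $\tau_{ij}\bar\tau_{ji}=0$ for $i\ne j$. We also have $\sum_j|\tau_{ji}|^2=(\frac n2+u_i^*Ru_i)dt$. With $p_i=1+\sigma_i^2$ it follows that
\begin{equation*}
|E_{ii}|^2=2r^2p_i\,dt,\qquad|E_{ij}|^2=r^2\big(p_j|\tau_{ij}|^2+p_i|\tau_{ji}|^2\big)\quad(i\ne j),
\end{equation*}
and each of these is shared equally between the real and imaginary parts. The martingale parts of the $\re E_{ii}$ are orthogonal. It\^o's formula for $\lambda_i=(2r)^{-1}\log p_i$ now gives, with independent Brownian motions $\beta_i'$,
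\begin{equation*}
d\lambda_i=\sqrt{a_i}\,d\beta'_i+r(1-a_i)dt+a_i\Big(\frac r2\sum_{j\ne i}\coth(r(\lambda_i-\lambda_j))+ru_i^*Ru_i-1\Big)dt.
\end{equation*}
The last bracket equals $F_i(\lambda)+ru_i^*Ru_i-\ell_i$. Put $d\beta_i=d\beta_i'+\sqrt{a_i}(ru_i^*Ru_i-\ell_i-e_i)dt$. The stated equation then holds, and it shows that $\beta$ is adapted to the filtration of $\lambda$. By the definition of $e_i$, $\beta$ is a martingale in this filtration, so it is a Brownian motion by L\'evy's theorem.
\end{proof}

\subsection{The memory term}

\begin{proposition}\label{memory}
For $i\le K$ and $0\le t\le Mn^{2/3}$ we have $\E|e_i(t)|\le Cn^{-1/3-\epsilon/2}$.
\end{proposition}

\begin{proof}
We reverse time from $t$. By Proposition \ref{reversal}, the reversed path is obtained by taking $A(0)$ from Lebesgue measure, running it under $\mathbb Q$ and weighting by a constant multiple of the martingale $e^{-\omega s}\Delta_\zeta(N(s))$. As the $\alpha_k$ are equal, $\Delta_\zeta$ is $\Delta_{-\rho}$ times a power of the determinant. From now on $\lambda$ refers to the reversed path, and $u_i$ is an eigenvector of $N(0)=I+A(0)A(0)^*$.

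Let $U$ be an independent Haar unitary matrix, let $N'=UNU^*$, and let $\mathcal G_s$ be generated by $(N',\lambda)$ up to time $s$. Lebesgue measure is invariant under $A\mapsto UAU^\top$, so by Lemma \ref{symplectic} the matrix $U$ is independent of $(N',\lambda)$ before weighting. After weighting, $U$ has conditional density $\Delta_{-\rho}(U^*N'(s)U)/\Xi(N'(s))$ given $\mathcal G_s$, and $N'$ is the process in Lemma \ref{pos} (ii) with respect to $(\mathcal G_s)$. Write $e^{r\nu_j(s)}$ and $v_j(s)$ for its eigenvalues and eigenvectors, so that $\nu(0)=2\lambda(0)$ and $v_i(0)=Uu_i$. Define
\begin{equation*}
\ell(s,x)=r\sum_k\chi(r(x-\nu_k(s))),\qquad w_j(s)=|\langle v_i(0),v_j(s)\rangle|^2.
\end{equation*}
By \eqref{meanR},
\begin{equation*}
m(s):=\E[r\,u_i^*Ru_i\mid\mathcal G_s]=\sum_jw_j(s)\,\ell(s,\nu_j(s)).
\end{equation*}
This is a martingale bounded by $rn$, with $m(0)=\ell_i$. Since $\mathcal G_t$ contains the path of the eigenvalues, Jensen's inequality gives $\E|e_i(t)|\le\E|m(t)-m(0)|$.

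We next bound the bracket of $m$, omitting $s$ from the notation. The function $-\chi'(u)=u^{-2}-(2\sinh\frac u2)^{-2}$ is comparable to $(1+u^2)^{-1}$, and $|\chi''|\le C|\chi'|$. Hence $\Lambda=-\partial_x\ell$ is positive and satisfies
\begin{equation}\label{Lambda}
\Lambda(x)\le C(1+r^2(x-x')^2)\Lambda(x'),\qquad|\Lambda'|\le Cr\Lambda.
\end{equation}
The equations in Lemma \ref{pos} give
\begin{equation*}
\frac{d\langle m\rangle}{ds}=\sum_{j\ne k}w_jw_k\frac{r^2(\ell(\nu_j)-\ell(\nu_k))^2}{4\sinh^2(r(\nu_j-\nu_k)/2)}+\sum_k\Big(\sum_jw_j\frac{\partial\ell(\nu_j)}{\partial\nu_k}\Big)^2.
\end{equation*}
By the first bound in \eqref{Lambda} the fraction in the first sum is at most $C\Lambda(\nu_j)\Lambda(\nu_k)$. In the second sum we use $\sum_k|\partial\ell(\nu_j)/\partial\nu_k|\le2\Lambda(\nu_j)$. For any $z>\nu_1$, integrating the second bound in \eqref{Lambda} gives $\Lambda(\nu_j)\le\Lambda(z)+Cr(\ell(\nu_j)-\ell(z))$. As the $w_j$ sum to one, we arrive at
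\begin{equation}\label{bracket}
\frac{d\langle m\rangle}{ds}\le C\Big(\sum_jw_j\Lambda(\nu_j)\Big)^2\le C\big(\Lambda(z)+r(m-\ell(z))\big)^2.
\end{equation}

We let $z$ follow a characteristic. Only differences of positions appear above, so we may remove the common drift from $\nu$. Put
\begin{equation*}
h=\sum_k\frac1{z-\nu_k},\qquad q=\sum_k\frac1{(z-\nu_k)^2},\qquad\frac{dz}{ds}=h,\qquad z(0)=\nu_1(0)+\frac1r.
\end{equation*}
If $\tilde\beta$ is the Brownian motion driving $\nu$, It\^o's formula gives
\begin{equation*}
dh=\sum_k\frac{d\tilde\beta_k}{(z-\nu_k)^2},\qquad dq=\sum_k\frac{2\,d\tilde\beta_k}{(z-\nu_k)^3}+q^2ds.
\end{equation*}

Condition on $\mathcal G_0$ and suppose that $\lambda(0)$ is regular. As $1/r\ge n^{1/3+\epsilon}$, at time zero we have $z-\nu_k\ge c(r^{-1}+n^{1/3}k^{2/3})$ for all $k$, and $z-\nu_i\le2/r$. Summing over $k$ shows that
\begin{equation*}
q(0)\le Q:=C(r/n)^{1/2},\qquad\text{and}\qquad Qt\le Cn^{-\epsilon/2}.
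\end{equation*}
Let $s_*$ be the first time at which $q=2Q$. Up to this time $z$ stays above $\nu_1$. On $[0,t\wedge s_*]$ the total drift of $q$ is at most $4Q^2t\le Q/2$, and its bracket is at most $32Q^3t$. So $\PP(s_*\le t)\le e^{-c/(Qt)}$, which is negligible. Moreover $\E(h(s\wedge s_*)-h(0))^2\le4Q^2t$ for $s\le t$.

Since $|\chi'(u)|\le u^{-2}$ we have $\Lambda(z)\le q$. Since $\chi(u)=u^{-1}-\frac12-(e^u-1)^{-1}$, and $e^u-1\ge u^2/2$ for $u>0$, we have $|\ell(z)-h+rn/2|\le2q/r$. At time zero \eqref{Lambda} gives $m-\ell(z)=\ell(\nu_i)-\ell(z)\le CQ/r$. Before $s_*$, the bound \eqref{bracket} therefore becomes
\begin{equation*}
\frac{d\langle m\rangle}{ds}\le C\big(Q^2+r^2(m(s)-m(0))^2+r^2(h(s)-h(0))^2\big).
\end{equation*}
We have $r^2t\le1$ for large $n$, and Gronwall's inequality gives
\begin{equation*}
\E(m(t\wedge s_*)-m(0))^2\le CQ^2t\le Cn^{-2/3-\epsilon}.
\end{equation*}
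As $|m|\le rn$, the events that $s_*\le t$ or that $\lambda(0)$ is not regular make a negligible contribution.
\end{proof}

\subsection{Proof of Theorem \ref{main} part (ii)}

\begin{proof}
The eigenvalues of $\frac14XX^\top$ satisfy
\begin{equation*}
d\mu_i=\sqrt{\mu_i/n}\,d\beta_i+\Big(\frac{\mu_i}nF_i(\mu)+\frac1{2n}\Big)dt,
\end{equation*}
and this system has a unique non-colliding strong solution \cite{Bru,GM}. We solve it with $\mu(0)=\lambda(0)$ and with the Brownian motion from Lemma \ref{eigsde}, which is independent of $\lambda(0)$. By Theorem \ref{invariant} the solution is the stationary process $\mu$. At each fixed time both configurations are regular outside an event of negligible probability.

We need moment bounds on $F_i$ under the density $V(\lambda)e^{-2\sum\lambda_j}$. Given $\lambda_n$ and the other gaps, the gap $u=\lambda_k-\lambda_{k+1}$ has density proportional to $f(u)e^{-2ku}$, where $f(u)=\prod_{i\le k<j}(\lambda_i-\lambda_j)$. This polynomial has non-negative coefficients and $f(0)=0$. The gap therefore dominates a Gamma variable of shape $2$ and rate $2k$. Integration by parts also gives $\E\sum_{i\le k<j}(\lambda_i-\lambda_j)^{-1}=\E[f'/f]=2k$. For $i\le K$ we deduce that
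\begin{equation}\label{Fbounds}
\E|F_i|\le CK,\qquad\|F_i\|_{3/2}\le Cn^2.
\end{equation}
By the second bound and H\"older's inequality, irregular configurations make a negligible contribution to each expectation below.

Let $x_i=\lambda_i-\mu_i$. Subtracting the two equations gives
\begin{equation*}
dx_i=\sum_{j\ne i}c_{ij}(x_j-x_i)\,dt+\xi_i\,dt+\big(\sqrt{a_i}-\sqrt{\mu_i/n}\big)d\beta_i,\qquad c_{ij}=\frac1{2(\lambda_i-\lambda_j)(\mu_i-\mu_j)},
\end{equation*}
where $c_{ij}=c_{ji}>0$ and
\begin{equation*}
\xi_i=a_ie_i+(1-a_i)(r-F_i(\lambda))+\Big(1-\frac{\mu_i}n\Big)F_i(\mu)-\frac1{2n}.
\end{equation*}
For regular configurations and $i\le K$, the quantity $1-a_i\le e^{-rn}$ is negligible and $|1-\mu_i/n|\le Cn^{-2/3+\delta}$. Proposition \ref{memory} and \eqref{Fbounds} give $\E|\xi_i|\le Cn^{-1/3-\epsilon/2}$. The martingale term has expected bracket at most $Cn^{-4/3+2\delta}$ per unit time.

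Put $\eta=n^{1/3-\delta/4}$. Choose an even convex $C^2$ function $\phi$ which vanishes on $[-\eta,\eta]$ and satisfies $|\phi'|\le1$, $\phi''\le2/\eta$ and $\phi(x)\ge|x|-2\eta$. We apply It\^o's formula to $\Phi=\sum_{i\le K}\phi(x_i)$, which starts from zero. At a time when both configurations are regular, the interaction terms $\phi'(x_i)c_{ij}(x_j-x_i)$ fall into three groups.
\begin{enumerate}[(i)]
\item The terms with $j\le K$ have a non-positive sum, because $c$ is symmetric and $\phi'$ is non-decreasing.
\item Each term with $K<j\le n/2$ is non-positive, because $|x_j|\le\eta$ by \eqref{rigid}.
\item For $j>n/2$ we have $c_{ij}\le Cn^{-2}$ and $\phi'(x_i)(x_j-x_i)\le|x_j|\le2n^{1/2+\delta}$. These terms sum to at most $CKn^{-1/2+\delta}$.
\end{enumerate}
Over a time $Mn^{2/3}$ the It\^o correction and the supremum of the martingale have expectation $o(1)$. Therefore
\begin{equation*}
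\E\sup_{t\le Mn^{2/3}}\Phi(t)\le CKn^{2/3}\big(n^{-1/3-\epsilon/2}+n^{-1/2+\delta}\big)+o(1)=o(\eta).
\end{equation*}
With probability tending to one we thus have $|x_i(t)|\le3\eta$ for all $i\le K$ and $t\le Mn^{2/3}$. This proves part (ii) with $c=\delta/5$.
\end{proof}

\end{document}
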